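\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\per}{\mathrm{per}}
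\newcommand{\Ad}{\mathrm{Ad}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spa}{Spa}

\begin{document}

\title{Ax-Schanuel for the Hodge-Tate period map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C\subset C'$ be complete algebraically closed extensions of $\QQ_p$. For a $C'$-point of any Shimura variety at infinite level at $p$, we bound from below the transcendence degree over $C$ of the field generated by its moduli and its Hodge-Tate periods. On the basic locus the bound is sharp, and it is the exact analog of the Ax-Schanuel theorem of Mok, Pila and Tsimerman. Elsewhere it is lowered by the codimension of the Newton stratum. For example, the $j$-invariants and Hodge-Tate periods of $n$ non-constant, pairwise non-isogenous elliptic curves with supersingular reduction have transcendence degree at least $2n+1$. The proof constructs derivations on the Fargues-Fontaine curve and shows that their leaves are algebraic.
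\end{abstract}

\maketitle

\section{Introduction}

\subsection{Functional transcendence of $\tau$}
Let $(G,\mathfrak X)$ be a Shimura datum, which we take to be adjoint. Let $S/\overline{\QQ}$ be a connected component of the associated Shimura variety at a neat level $K_pK^p$. A component $\mathfrak X^+$ of $\mathfrak X$ maps to two algebraic varieties: to $S(\CC)$ by uniformization, and to a flag variety by the Hodge filtration. The Ax-Schanuel theorem says that the weakly special subvarieties of $S$ account for all unexpected algebraic relations between these two maps. It is due to Pila and Tsimerman \cite{PT} for products of modular curves.

\begin{theorem}[Mok-Pila-Tsimerman \cite{MPT}]\label{thm:MPT}
Let $\tau$ be a holomorphic map of generic rank $d$ from a connected complex manifold to $\mathfrak X^+$, and let $\xi$ be the induced map to $S(\CC)$. If $Z$ is the smallest weakly special subvariety containing the image of $\xi$, then
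\[ \trdeg_\CC \CC(\xi,\tau)\geq \dim Z+d. \]
\end{theorem}

\subsection{An analog for the Hodge-Tate period map}
Howe \cite{Howe} showed that the Hodge-Tate filtration satisfies an analog of Schneider's theorem on $\tau$ and $j(\tau)$. In this paper we show that it also satisfies an analog of Theorem \ref{thm:MPT}. The domain $\mathfrak X^+$ is replaced by the $K_p$-torsor $S_\infty\to S$ of infinite level at $p$, with its Hodge-Tate period map $\pi_\HT$ to a flag variety $\Fl$ of $G$ \cite{ScholzeTorsion, CS}.

Let $C\subset C'$ be complete algebraically closed extensions of $\QQ_p$, and fix $\overline{\QQ}\subset C$. We think of $C$ as a field of constants and of $C'$ as a field of functions. A point $x\in S_\infty(C')$ has images
\[ \xi\in S(C'),\qquad \tau=\pi_\HT(x)\in \Fl(C'). \]
After trivializing $\ZZ_p(1)$, the Hodge-Tate comparison at $x$ gives a tensor isomorphism $\iota$ from the graded pieces of the Hodge filtration at $\xi$ to those of the filtration $\tau$. Its entries are the Hodge-Tate periods of $x$. Triples $(\xi,\tau,\iota)$ are parameterized by an algebraic variety $\Hc$ of dimension $\dim G$, fibered over $S\times \Fl$, and we write
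\[ \per(x)=(\xi,\tau,\iota)\in \Hc(C'). \]
For a $C'$-point $y$ of a variety over $C$, we write $C(y)\subset C'$ for its field of definition. We attach three further invariants to $x$.

\begin{itemize}
\item The point $\xi$ lies on a smallest special subvariety, whose adjoint group is a product of $\QQ$-simple factors. Let $H$ be the product of the factors on which the component of $\xi$ is not defined over $C$. Fixing the other components gives the smallest weakly special subvariety $Z\subset S_C$ containing $\xi$.
\item Let $d(\xi)$ be the least $d$ such that $\xi$ is defined over the completed algebraic closure of $C(y_1,\dots,y_d)$ for some $y_i\in C'$. It vanishes exactly when $\xi\in S(C)$, and it equals $d$ at the Gauss point of a $d$-dimensional polydisc in $S_C$.
\item The filtration $\tau$ defines a modification of the trivial $G$-bundle on the Fargues-Fontaine curve. Let $\beta(x)$ be the degree of the positive slope part of its adjoint bundle. In the notation of \cite{CS} this is $\langle 2\rho,\nu_b\rangle$, the codimension in $\Fl$ of the Newton stratum containing $\tau$. We call $x$ \emph{basic} if $\beta(x)=0$.
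\end{itemize}

\begin{theorem}\label{thm:main}
For every $x\in S_\infty(C')$,
\begin{align}
\trdeg_C C(\xi,\tau)&\geq \dim Z+d(\xi)-\beta(x), \label{eq:main1}\\
\trdeg_C C(\per(x))&\geq \dim H-\dim Z+d(\xi)-\beta(x). \label{eq:main2}
\end{align}
\end{theorem}

There is no hypothesis on the type of the Shimura datum, on $p$, or on the reduction of $\xi$.

\begin{remark}
If $x$ is basic, $Z=S$ and $\trdeg_C C(\xi)=d(\xi)$, then both inequalities are equalities, by counting the dimensions of the fibers over $S$. The term $\beta(x)$ cannot be dropped: an elliptic curve with ordinary reduction has $\tau\in\mathbb P^1(\QQ_p)$, whatever its $j$-invariant.
\end{remark}

\begin{remark}
Howe and Klevdal extended the theorem of \cite{Howe} to basic admissible pairs \cite{HK1}, and proved an Ax-Lindemann theorem comparing the two rigid analytic structures on a basic \emph{local} Shimura variety \cite{HK2}. In \cite{HK3} they formulate an Ax-Schanuel conjecture in that setting. Their theorems concern objects defined over a discretely valued field, where a Galois action is available, and they ask in \cite{HK2} what happens over $C$. Theorem \ref{thm:main} is a statement over $C$, but it concerns global Shimura varieties and algebraic relations, and we make no claim about their conjecture. Chambert-Loir and Loeser \cite{CLL} proved an Ax-Lindemann theorem for a different map, the Schottky uniformization of a product of curves. We know of no earlier Ax-Schanuel theorem for the global map $\pi_\HT$, even on a product of modular curves.
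\end{remark}

The difficulty is that $S_\infty$ is not a manifold, so $\xi$ and $\tau$ satisfy no differential equation in the usual sense. Our main tool, Proposition \ref{prop:der}, supplies a differential calculus on the Fargues-Fontaine curve instead. The other inputs are the classification of vector bundles on that curve, the de Rham comparison for Shimura varieties, and the complex Ax-Schanuel theorem for the standard principal bundle. They are recalled in Section \ref{sec:Recollections}.

\subsection{Period mappings}
Theorem \ref{thm:main} gives the usual geometric forms of the Ax-Schanuel and Ax-Lindemann theorems for $\pi_\HT$.

\begin{corollary}\label{cor:geom}
Let $x\in S_\infty(C')$.
\begin{enumerate}
\item Suppose $x$ is basic and $(\xi,\tau)$ lies on an algebraic subvariety $W\subset (S\times \Fl)_C$. If $d(\xi)>\dim W-\dim S$, then $\xi$ lies on a proper weakly special subvariety of $S_C$.
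\item Suppose $\tau$ lies on an algebraic subvariety $W\subset \Fl_C$. If $d(\xi)\geq \dim W+\beta(x)$, then the Zariski closure of $\xi$ in $S_C$ is weakly special.
\end{enumerate}
\end{corollary}

The hypothesis of (2) holds, for instance, whenever $x$ is basic and $\tau$ is the Gauss point of a polydisc of full dimension in $W$.

The theorem is most explicit for elliptic curves. Given $E/C'$, choose a model over a finite extension of $C(j(E))$ and a nonzero tangent vector at the origin of this model. The Hodge-Tate periods $\omega_1,\omega_2$ are the coordinates of this vector under $\Lie E\hookrightarrow T_pE(-1)\otimes C'$, in a basis of $T_pE(-1)$. We set $\tau=[\omega_1:\omega_2]$.

\begin{corollary}\label{cor:ell}
Let $E_1,\dots,E_n$ be pairwise non-isogenous elliptic curves over $C'$ whose invariants $j_i$ are not in $C$. Put $d=d(j_1,\dots,j_n)\geq 1$. If $m$ of the curves have supersingular reduction, then
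\[ \trdeg_C C(j_i,\omega_{i,1},\omega_{i,2}: 1\leq i\leq n)\geq n+m+d. \]
If $m=n$, then also $\trdeg_C C(j_1,\dots,j_n,\tau_1,\dots,\tau_n)\geq n+d$.
\end{corollary}

\subsection{Outline}
Section \ref{sec:Recollections} states the results we use. Section \ref{sec:Proofs} contains the proofs of Theorem \ref{thm:main} and its corollaries. Section \ref{sec:Generalizations} states a numerical counterpart that remains open.

\section{Recollections}\label{sec:Recollections}

\subsection{The Fargues-Fontaine curve}
The following facts are in \cite{FF}. Fix a basis $\varepsilon$ of $\ZZ_p(1)$ and put $t=\log[\varepsilon]$. Period rings are those of $C'$ unless another field is indicated. They are functorial for isometric embeddings of fields.

The curve is $X=\operatorname{Proj}P$, where $P=\bigoplus_{d\geq 0}P_d$ and $P_d=B^{\varphi=p^d}=H^0(\Oc(d))$. Here $P_0=\QQ_p$, and each $P_d$ is a $\QQ_p$-Banach space. The closed points of $X$ correspond to the $\QQ_p$-lines in $P_1$, and for $d\geq1$ each nonzero element of $P_d$ is a product of $d$ elements of $P_1$. The residue field $C_y$ at a closed point $y$ is a complete algebraically closed extension of $\QQ_p$. Multiplication and the evaluation maps $P_d\to C_y$ are continuous.

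The element $t$ cuts out a point $\infty$ with residue field $C'$, completed local ring $B_\dR^+$, and complement $\operatorname{Spec}B_e$. Evaluation at $\infty$ gives an exact sequence
\begin{equation}\label{eq:fund}
0\to\QQ_pt\to P_1\xrightarrow{\ \theta\ }C'\to 0,
\end{equation}
and $\log[\cdot]:1+\mathfrak m_{C'^\flat}\to P_1$ is a homeomorphism. We fix $s\in P_1(C)$ with $\theta(s)=1$, and use it to trivialize $\Oc(1)$ near $\infty$.

\begin{theorem}[Fargues-Fontaine \cite{FF}]\label{thm:FF}
Every vector bundle on $X$ is a direct sum of stable bundles $\Oc(\lambda)$, $\lambda\in\QQ$, and slopes add under tensor products. One has $H^1(\Oc(\lambda))=0$ for $\lambda\geq0$. The space $H^0(\Oc(\lambda))$ is zero for $\lambda<0$ and infinite dimensional for $\lambda>0$.
\end{theorem}

We call a bundle \emph{positive} if all its slopes are $>0$, and we write $E^+$ for the largest positive subbundle of $E$. We will use the following consequences freely. A quotient bundle of a positive bundle is positive, and a proper subsheaf of a positive bundle has smaller degree. Every subsheaf of $E$ has degree at most $\deg E^+$. The space $H^0(E)/H^0(E^+)$ is finite dimensional, and $H^0(E)$ is finite dimensional exactly when $E^+=0$.

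\subsection{The de Rham lattice}\label{ss:lattice}
Let $\Pc\to S$ be the standard principal $G$-bundle, with its flat connection. For a representation $V$ of $G_{\QQ_p}$, let $\VV$ be the local system defined by $S_\infty$, and let $D(V)=\Pc\times^GV$ be the filtered automorphic bundle with connection.

\begin{theorem}[Liu-Zhu \cite{LZ}, Diao-Lan-Liu-Zhu \cite{DLLZ}]\label{thm:DLLZ}
The local system $\VV$ is de Rham, and its associated filtered bundle with connection is $D(V)$. This identification is compatible with tensor products, Hecke correspondences, and morphisms of Shimura data.
\end{theorem}

By \cite[\S7]{ScholzeHodge}, there is therefore a $\BB^+_\dR$-lattice $\Lambda(V)\subset\VV\otimes\BB_\dR$ with the following description. Given a perfectoid algebra $R$, a point $f\in S(R)$ and a lift $\tilde f\in S(\BB_\dR^+(R))$, we have $\Lambda(V)(R)=\tilde f^*D(V)$. The identifications for two lifts differ by the Taylor series of the connection. In particular $\Lambda(V)/t=f^*D(V)$, and the lattices $t^i\VV\otimes\BB_\dR^+$ induce the Hodge filtration on this quotient.

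A point $x\in S_\infty(C')$ trivializes $\VV$. By the Cartan decomposition there is an element
\begin{equation}\label{eq:cartan}
h=k\,\mu(t)\,k',\qquad k,k'\in G(B_\dR^+),
\end{equation}
with $\Lambda_x(V)=h(V\otimes B_\dR^+)$ for all $V$. Here $\mu$ is a minuscule cocharacter over $\overline\QQ$ giving the type of the Hodge filtration. The element $h$ is unique up to right multiplication by $G(B_\dR^+)$. Reducing the isomorphisms $h:V\otimes B_\dR^+\to\Lambda_x(V)$ modulo $t$ gives a frame $\phi\in\Pc(C')$ above $\xi$.

Write $\gf=\Lie G=\gf_{-1}\oplus\gf_0\oplus\gf_1$ for the weight spaces of $\mu$. Let $Q$ and $Q'$ be the parabolic subgroups with Lie algebras $\gf_{\leq0}$ and $\gf_{\geq0}$, and let $M=Q\cap Q'$. Let $\Yc$ be the quotient of $G\times G$ by the relations $(k,k')\sim(kq,q'^{-1}k')$, where $q\in Q$ and $q'\in Q'$ have the same image in $M$. The reductions of $k$ and $k'$ define a point
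\[ \bar h=(\bar k,\bar k')\in\Yc(C') \]
that depends only on $h$.

In these terms $\Fl=G/Q$ and $\tau=\bar kQ$. The Hodge filtration, written in the frame $\phi$, is the point $z=Q'\bar k'$ of $Q'\backslash G$. The isomorphism $\iota$ sends the class of $\phi(\bar k'^{-1}v)$ to the class of $\bar kv$, for each weight vector $v$ of $\mu$. Thus $\per(x)$ is an algebraic function of $(\phi,\bar h)$. Conversely, $\per(x)$ and $\bar h$ determine $\phi$ up to a conjugate of the unipotent radical of $Q'$, which has dimension $\dim S$.

Finally, let $\gf_x$ be the bundle on $X$ obtained by modifying $\gf\otimes\Oc$ at $\infty$ along $\Lambda_x(\gf)$. Then $\beta(x)=\deg\gf_x^+$.

\subsection{Ax-Schanuel for the principal bundle}
The monodromy group of $\Pc$ is Zariski dense in $G$. The following is then a special case of \cite[Theorem 1.1]{BT}; see also \cite[Theorem A]{BCFN}.

\begin{theorem}[Bakker-Tsimerman, Bl\'azquez-Sanz-Casale-Freitag-Nagloo]\label{thm:BT}
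Let $W\subset\Pc_\CC$ be an irreducible algebraic subvariety, and let $W_0$ be an irreducible analytic component of its intersection with a horizontal leaf. If $\dim W<\dim G+\dim W_0$, then the image of $W_0$ in $S(\CC)$ lies in a proper weakly special subvariety.
\end{theorem}

\section{Proofs}\label{sec:Proofs}

The idea is as follows. Near any point, $h$ can be chosen so that $\phi$ is a horizontal frame, and Theorem \ref{thm:BT} then bounds the transcendence degree of $(\phi,\bar h)$ from below. To pass to $\per(x)$ we need an \emph{upper} bound for the transcendence degree of $\bar h$ over $\tau$. This is possible because, up to a constant, the same $h$ extends from the punctured formal neighborhood of $\infty$ to all of $X\setminus\infty$. Its derivatives generate a positive bundle on $X$. Positivity forces the leaf swept out by $h$ to be algebraic, and a count of degrees gives the upper bound.

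\subsection{Three lemmas}

\begin{lemma}\label{lem:mod}
Let $E$ be a positive bundle of degree $e$. Consider a family of maps $\ell_i:E\to C_{y_i}$ to skyscraper sheaves whose common kernel $T$ satisfies $T^+=0$. Then one can choose $e$ of these maps whose common kernel is a trivial bundle, and for which $H^0(E)\to\bigoplus C_{y_i}$ is surjective.
\end{lemma}

\begin{proof}
Suppose $E'$ has slopes $\geq0$ and $\ell:E'\to C_y$ is nonzero on $E'^+$. We claim that $\ker\ell$ has slopes $\geq 0$. If not, it has a quotient bundle $(\ker\ell)/N$ of negative degree, so $\deg E'/N\leq0$. As $E'$ has slopes $\geq 0$, the sheaf $E'/N$ must then be a trivial bundle. Hence $E'^+\subset N\subset\ker\ell$, a contradiction.

Now choose the maps one at a time. If the common kernel $E'$ of the first $j<e$ has slopes $\geq0$ and degree $e-j$, then $E'^+$ is nonzero, so it is not contained in $T$ and the claim applies to some $\ell_i$. After $e$ steps the kernel has slopes $\geq 0$ and degree $0$. It is thus trivial, and its $H^1$ vanishes.
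\end{proof}

For a complete algebraically closed subfield $k\subset C'$, write $k\{y\}$ for the completed algebraic closure of $k(y)$ in $C'$. Given finitely many elements of $C'$, we can adjoin them one at a time and skip those already present. This gives a chain
\begin{equation}\label{eq:chain}
C=k_0\subsetneq k_1\subsetneq\dots\subsetneq k_m,\qquad k_j=k_{j-1}\{y_j\},
\end{equation}
in which each $y_j$ is one of the given elements and $k_m$ contains them all.

\begin{lemma}\label{lem:move}
Let $k'=k\{y\}$ with $y\notin k$, and let $C''\supset k'$ be complete and algebraically closed. Fix finitely many elements of $k'$ and $\epsilon>0$. For every sufficiently small $\eta\in C''$ there is an isometric $k$-embedding $\sigma:k'\to C''$ with $\sigma(y)=y+\eta$ that moves each of the fixed elements by less than $\epsilon$.
\end{lemma}

\begin{proof}
If $|\eta|$ is less than the distance from $y$ to $k$, then $|y+\eta-c|=|y-c|$ for all $c\in k$. So $y\mapsto y+\eta$ defines an isometric embedding $\sigma_\eta$ of the completion $k^*$ of $k(y)$, and $\sigma_\eta$ tends pointwise to the inclusion as $\eta\to0$. By approximation we may assume that the fixed elements lie in a finite extension $k^*(w)$. By continuity of roots, $\sigma_\eta$ extends to $k^*(w)$ in such a way that $\sigma_\eta(w)\to w$. Extend it further to the algebraic closure and complete. These extensions are isometric because $k^*$ is complete.
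\end{proof}

We say that we are in the \emph{product case} if $S=\prod S_i$ according to the $\QQ$-simple factors of $G$. A point is \emph{Hodge generic} if it lies on no proper special subvariety. The third lemma is the translation of Theorem \ref{thm:BT} to differential fields.

\begin{lemma}\label{lem:diffAS}
Assume the product case. Let $\kappa\supset\overline\QQ$ be a field, and let $\Dc$ be a Lie algebra of derivations of $\kappa$ with field of constants $C_0$. Let $\phi\in\Pc(\kappa)$ be such that $\delta\phi$ is horizontal for all $\delta\in\Dc$. Suppose its image $\xi\in S(\kappa)$ is Hodge generic and has no component $\xi_i$ defined over $C_0$. Then for any finite tuple $w$ in $\kappa$,
\[ \trdeg_{C_0}C_0(\phi,w)\geq\dim G+\operatorname{rank}(\delta w)_{\delta\in\Dc}. \]
\end{lemma}

\begin{proof}
View the affine coordinates of $(\phi,w)$ as linear forms on $\kappa\Dc$. Choose among them a basis $y_1,\dots,y_r$ of their span, and choose $D_i\in\kappa\Dc$ with $D_iy_j=\delta_{ij}$. The elements of $\kappa\Dc$ that kill all $y_j$ form a Lie algebra which is normalized by the $D_i$ and contains the $[D_i,D_j]$. So the $D_i$ induce commuting derivations of its field of constants $\kappa_1$, which contains $C_0(\phi,w)$. Taylor expansion $\kappa_1\to\kappa_1[[u_1,\dots,u_r]]$ now gives series $\phi(u),w(u)$ whose Jacobian has rank $r$. The series $\phi(u)$ is horizontal and no $\xi_i(u)$ is constant. The transcendence degree of these series over $\kappa_1$ is at most $\trdeg_{C_0}C_0(\phi,w)$.

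Their coefficients lie in a countable field, which we embed in $\CC$ over $\overline\QQ$. Let $W$ be the Zariski closure of $\phi(u)$. The formal map $\phi(u)$ factors through an irreducible component $W_0$ of the intersection of $W$ with a leaf, and $\dim W_0$ is at least the rank $r'$ of the Jacobian of $\phi(u)$. A weakly special subvariety through the Hodge generic point $\xi(0)$ is a fiber of a projection of $\prod S_i$, so no proper one contains $\xi(u)$. Theorem \ref{thm:BT} gives $\dim W\geq\dim G+r'$. Adjoining $w(u)$ raises the rank from $r'$ to $r$, and so it raises the transcendence degree by at least $r-r'$.
\end{proof}

\subsection{Derivations on the Fargues-Fontaine curve}
By an \emph{analytic function} we mean a rigid analytic function on a closed polydisc defined over $C$. We say that a subfield $\kappa\subset C'$ is \emph{analytically closed} if $f(y)\in\kappa$ for each such $f$ and each tuple $y$ from $\kappa$ in its domain. A derivation $\delta$ of $\kappa$ is \emph{analytic} if moreover $\delta f(y)=\sum\partial_if(y)\delta y_i$ for all such $f$ and $y$. The bracket of two analytic derivations is analytic.

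\begin{proposition}\label{prop:der}
Let $u$ be a finite tuple in $B_e$ that is not contained in $B_e(C)$. There are a field $L\subset\operatorname{Frac}B_e$ containing $u$ and $B_e(C)$, and a $\QQ_p$-Lie algebra $\Dc$ of $B_e(C)$-linear derivations of $L$, with the following properties.
\begin{enumerate}
\item The vectors $\delta u$, $\delta\in\Dc$, have entries in $B_e$ with poles of bounded order. The bundle on $X$ that they generate is nonzero and positive.
\item $\Dc$ preserves $L\cap B_\dR^+$. The residue field $\kappa\subset C'$ of this ring is analytically closed, and $\Dc$ acts on it by analytic derivations.
\item Let $L_0\subset L$ be the field of constants of $\Dc$. For every $L_0$-linear derivation $\delta:L\to B_\dR$, the vector $\delta u$ is in the $B_\dR$-span of $\Dc u$.
\end{enumerate}
\end{proposition}

To prove this we attach a tangent bundle to each finite subset $a\subset P_1$. A \emph{relation} of $a$ is either
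\begin{itemize}
\item a homogeneous polynomial $\Psi$ over the graded ring $P(C)$, in variables of degree one, with $\Psi(a)=0$, or
\item an analytic function $f$ with $f(\theta(a))=0$.
\end{itemize}
Their differentials at $a$ are maps of sheaves $d\Psi:\Oc(1)^a\to\Oc(\deg\Psi)$ and $df:\Oc(1)^a\to C'$, where $C'$ is placed at $\infty$. Let $T_a\subset\Oc(1)^a$ be the common kernel of all of these. A global section of $T_a$ is in particular a function $a\to P_1$. For $a\subset a'$, restriction maps $T_{a'}$ to $T_a$.

The next lemma is where we use that $C$ is complete and algebraically closed. The Banach implicit function theorem is applied to Banach-Colmez spaces in the same way by Howe and Li \cite{HL}.

\begin{lemma}\label{lem:key}
If $a\not\subset P_1(C)$, then $T_a^+\neq0$.
\end{lemma}

\begin{proof}
Suppose $T_a^+=0$. The sheaf $T_a$ is the common kernel of the maps $df$ and of the maps $d\Psi$ followed by evaluation at closed points. Apply Lemma \ref{lem:mod} to $\Oc(1)^a$ and this family. The relations it selects define an analytic map of $\QQ_p$-Banach spaces, from a neighborhood of $a$ in $P_1^a$ to $\bigoplus C_{y_i}$. Its derivative at $a$ is surjective, and has a finite dimensional and hence complemented kernel. By the implicit function theorem, the zero set of this map is locally compact near $a$.

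By \eqref{eq:fund}, $\theta(a)\not\subset C$. Let $k'=k\{y\}$ be the last step of a chain \eqref{eq:chain} for $\theta(a)$. Then $y=\theta(b)$ for some $b\in a$, and $a\subset P_1(k')$ by \eqref{eq:fund}. For any isometric $k$-embedding $\sigma:k'\to C'$, the point $\sigma(a)\in P_1^a$ satisfies every relation of $a$. Write the elements of $a$ in the form $\log[w]$ with $w\in k'^\flat=\varprojlim k'$. We see that $\sigma(a)$ is as close to $a$ as we like, provided $\sigma$ moves a suitable finite subset of $k'$ little enough.

By Lemma \ref{lem:move}, the continuous function $v\mapsto\theta(v(b))$ therefore maps every neighborhood of $a$ in the zero set onto a neighborhood of $y$ in $C'$. This is impossible, because $C'$ is not locally compact.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:der}]
Choose $c\geq 1$ so that the entries of $t^cu$ lie in $P_c$. Factor the nonzero entries, and let $a_0\subset P_1$ be the set of factors. Then $a_0\not\subset P_1(C)$. We will twice use the following remark, which is proved by looking at poles.
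\begin{equation}\label{eq:factors}
\parbox{0.85\textwidth}{If $b_j\in P_1$ are nonzero and pairwise non-proportional, $m_j\geq1$, and $v_j\in P_1$ satisfy $\sum m_jv_j/b_j=0$, then $v_j\in\QQ_pb_j$ for all $j$.}
\end{equation}

\emph{Step 1: the field $L$.} We adjoin everything that is defined implicitly by $a_0$, in analogy with the exponential algebraic closure of \cite{Kirby}. Call a finite set $a\supset a_0$ \emph{admissible} if $H^0(T_a)\to H^0(T_{a_0})$ has finite dimensional kernel. The union of two admissible sets is admissible. If $a$ is admissible, a finite set $a'\supset a$ is admissible exactly when the sections of $T_{a'}$ that vanish on $a$ form a finite dimensional space.

Let $A\subset P_1$ be the union of the admissible sets. The linear relations show that $A$ is a $\QQ_p$-subspace containing $P_1(C)$. Let $\Ac\subset P$ be the graded $\QQ_p$-algebra generated by $A$, and let $L$ be its field of fractions of degree zero.

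Let $a$ be admissible and $b\in P_1$. Suppose $\theta(b)=f(\theta(a))$ for an analytic $f$, or $\theta(b)\theta(b')=1$ for some $b'\in a$. Then a section $v$ of $T_{a\cup\{b\}}$ that vanishes on $a$ has $v(b)\in\QQ_pt$, so $b\in A$. Hence $\kappa:=\theta(A)$ is an analytically closed field.

Next, take a nonzero homogeneous element $\Psi(a)$ of $\Ac$ and write it as a scalar times $\prod b_j^{m_j}$, with the $b_j$ pairwise non-proportional. Differentiating this relation and using \eqref{eq:factors} shows that $b_j\in A$. So every nonzero element of $L$ is a power of $t/s$ times a product of ratios $b/b'$ with $b,b'\in A\setminus\QQ_pt$. In particular $L\cap B_\dR^+$ has uniformizer $t/s$ and residue field $\kappa$.

\emph{Step 2: the derivations.} Let $a\subset a'$ be admissible. The kernel of $T_{a'}^+\to T_a^+$ has finite dimensional $H^0$, so it has slopes $\leq0$. Therefore
\[ \deg T_{a'}^+\leq\deg\operatorname{im}(T_{a'}^+\to T_a^+)\leq\deg T_a^+. \]
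Choose an admissible $a_1$ for which $e=\deg T_{a_1}^+$ is minimal. By Lemma \ref{lem:key}, $e\geq1$. From now on $a$ and $a'$ denote admissible sets containing $a_1$. Both inequalities are then equalities. So $T_{a'}^+\to T_a^+$ is surjective, its kernel is a trivial bundle, and it is surjective on global sections.

The maps $v\mapsto\theta(v(b))$, $b\in a_1$, have common kernel contained in a trivial bundle. By Lemma \ref{lem:mod} there are $b_1,\dots,b_e\in a_1$ such that
\[ \ell:T_a^+\to C'^e,\qquad v\mapsto(\theta(v(b_i)))_i \]
is surjective on global sections and has a trivial bundle as kernel. This holds first for $a=a_1$, and then for all $a$ by the preceding paragraph. Define
\[ \Dc=\bigl\{\delta\in\varprojlim\nolimits_aH^0(T_a^+):\ \ell(\delta)\in\QQ_p^e\bigr\}. \]
A filtered inverse limit of nonempty finite dimensional affine spaces is nonempty. So $\Dc$ surjects onto $\{v\in H^0(T_a^+):\ell(v)\in\QQ_p^e\}$. These sections include all sections of the trivial bundle $\ker\ell$, and their images span $C'^e$. Hence $\Dc$ generates $T_a^+$.

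An element $\delta\in\Dc$ is a map $A\to P_1$ killed by the differentials of all relations. It thus extends to a graded $P(C)$-linear derivation $\Ac\to P$. We claim that $a'=a\cup\delta(a)$ is admissible. The equations
\[ d\Psi(\delta a)=0,\qquad df(\delta a)=0,\qquad \theta(\delta b_i)=\ell(\delta)_i \]
are relations of $a'$. Differentiate them along a section $v$ of $T_{a'}$ that vanishes on $a$. We find that $v\circ\delta$ is a section of $T_a$ with $\theta(v(\delta b_i))=0$ for all $i$. Such sections form a finite dimensional space, because $H^0(\ker\ell)$ and $H^0(T_a)/H^0(T_a^+)$ are finite dimensional. This proves the claim.

So $\delta$ preserves $A$ and $\Ac$, and acts on $L$. By Step 1 it preserves $L\cap B_\dR^+$. The analytic relations show that the induced derivation $\bar\delta$ of $\kappa$ is analytic. This gives (2).

Let $F_0\subset\Oc(1)^{a_0}$ be the image of $T_{a_1}^+$. It is positive and is generated by $\Dc a_0$. It is nonzero, since $H^0(T_{a_1}^+)$ is infinite dimensional and $a_1$ is admissible. The bundle generated by $\Dc u$ is a quotient of $F_0$. If it were zero, then by \eqref{eq:factors} $F_0$ would be a subsheaf of a trivial bundle, which is impossible. This gives (1).

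\emph{Step 3: brackets.} Let $\delta,\delta'\in\Dc$. Their bracket is a graded $P(C)$-linear derivation of $\Ac$ which is analytic on $\kappa$ and kills the $\theta(b_i)$. So $[\delta,\delta']a\in H^0(T_a)$, and to see that $[\delta,\delta']\in\Dc$ we must show that this section lies in $T_a^+$.

Fix $\delta$ and put $a'=a\cup\delta(a)$. The sections $\delta'a'$, $\delta'\in\Dc$, generate $T_{a'}^+$. We claim that $\delta'a'\mapsto[\delta,\delta']a$ extends to a map of sheaves $T_{a'}^+\to T_a/T_a^+$. Since the target is torsion free, it is enough to check this at the generic point. There the vectors $\delta'a'$ have coordinates in $L$, so the linear relations among them are generated by those with coefficients in $L$. If $\sum\lambda_j\delta_j'a'=0$ with $\lambda_j\in L$, then
\[ \sum\lambda_j[\delta,\delta'_j]a=\sum\lambda_j\,\delta(\delta_j'a)=-\sum\delta(\lambda_j)\,\delta_j'a, \]
which lies in the generic fiber of $T_a^+$. This proves the claim. The map is zero, because its source is positive and its target has slopes $\leq 0$. Thus $\Dc$ is a Lie algebra.

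\emph{Step 4: algebraicity.} Let $\rho$ be the rank of $F_0$ and $\lambda>0$ its smallest slope. We show that
\begin{equation}\label{eq:alg}
\trdeg_{L_0}L_0(a_0/s)\leq\rho.
\end{equation}
Every $L_0$-linear derivation of $L_0(a_0/s)$ with values in $B_\dR$ is then a linear combination of restrictions of elements of $\Dc$. As this field contains $u$, (3) follows. The argument adapts the algebraicity criterion for formal schemes with ample normal bundle \cite{Hartshorne, Bost, BM}.

For $N\geq1$ put $W=\bigoplus_{|\alpha|\leq N}\Oc(-|\alpha|)$, with $\alpha$ running over the exponents of monomials in $a_0$. A word $\omega=\delta_1\cdots\delta_j$ in $\Dc$, possibly empty, defines a map
\[ W\to\Oc,\qquad w\mapsto\langle\omega,w\rangle=\sum_\alpha w_\alpha\,\omega(a_0^\alpha). \]
Let $W^j$ be the common kernel of the words of length $<j$. These are subbundles, and they stabilize to a subbundle $W^\infty$.

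At the generic point the pairing extends to all differential operators generated by $L$ and $\Dc$, and it is left $L$-linear in the operator. An element $w$ of $W^j$ kills the operators of order $<j$. So $\langle\delta_1\cdots\delta_j,w\rangle$ is a symmetric $L$-multilinear function of $\delta_1,\dots,\delta_j\in L\Dc$. It vanishes if $\delta_ja_0=0$, so it defines a symmetric form on the generic fiber of $F_0$. Wherever $w$ is regular, this form is regular on the generating sections $\Dc a_0$. We obtain injections
\[ W^j/W^{j+1}\hookrightarrow(\operatorname{Sym}^jF_0)^\vee. \]

If $r_j$ is the rank of $W^j/W^{j+1}$, then $r_j\leq\binom{j+\rho-1}{j}$ and $\deg W^j/W^{j+1}\leq-j\lambda r_j$. On the other hand $W/W^\infty$ has rank $r=\sum r_j$ and slopes $\geq-N$. Hence $\lambda\sum jr_j\leq Nr$. The terms with $j>2N/\lambda$ therefore contribute at most $r/2$ to $\sum r_j$, and so $r=O(N^\rho)$.

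Now $r$ is the rank of the matrix $(\omega((a_0/s)^\alpha))_{\omega,\alpha}$ over $L$. The space of linear relations among its columns is stable under $\Dc$, so its reduced echelon basis has entries in $L_0$. It follows that $r$ is the dimension of the $L_0$-span of the monomials of degree $\leq N$ in $a_0/s$. This proves \eqref{eq:alg}.
\end{proof}

\subsection{Parallel transport}
The connection identifies the de Rham lattices at nearby points, and we now show that this identification is defined over $B_e$. Near classical points this is closely related to Shimizu's monodromy theorem \cite{Shimizu}, which was extended to type I points in \cite{DY}. We need it for an arbitrary field $C$. The proof uses the standard decompletion method, as in \cite{Faltings, LZ}.

\begin{proposition}\label{prop:transport}
Let $x_0\in S_\infty(C)$ lie over $\xi_0$. Every sufficiently small polydisc $U\subset S_C^{\mathrm{an}}$ around $\xi_0$ has the following property. For any $C'\supset C$ and any $x\in S_\infty(C')$ over a point $\xi\in U(C')$, there is $g\in G(B_e)$ such that $g\Lambda_x=\Lambda_{x_0}\otimes B_\dR^+$, and the reduction of $g$ modulo $t$ is parallel transport in $\Pc$ from $\xi$ to $\xi_0$.
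\end{proposition}

\begin{proof}
Let $\LL$ be the local system defined by a $K_p$-stable lattice in $\gf$, and put $D=D(\gf)$ and $n=\dim S$. Work on an affine open of $S$ on which $D$ is free and which has \'etale coordinates $y_1,\dots,y_n$. Lift $y(\xi_0)$ to $\tilde y\in B_\dR^+(C)^n$. For large $m$, the formula $y=\tilde y+p^m(T-1)$ defines an open immersion of $\TT=\Spa C\langle T_1^{\pm1},\dots,T_n^{\pm1}\rangle$ into $S_C^{\mathrm{an}}$ that sends $1$ to $\xi_0$. It also defines a lift of this map to
\[ \hat A=\varprojlim\nolimits_j(B_\dR^+(C)/t^j)\langle T^{\pm1}\rangle. \]
By taking $m$ large, we make $\LL|_\TT$ trivial modulo as high a power of $p$ as we wish.

Let $\TT_\infty$ be the perfectoid cover obtained by extracting all $p$-power roots of the $T_i$. Its group $\Gamma$ has generators $\gamma_i$ with $\gamma_i[T_i^\flat]=[\varepsilon][T_i^\flat]$. Embed $\hat A$ in $\BB_\dR^+(\TT_\infty)$ by $T\mapsto[T^\flat]$. By \S\ref{ss:lattice}, $\hat D=D\otimes\hat A$ is an $\hat A$-structure on $\Lambda(\gf)(\TT_\infty)$, and $\gamma_i$ acts on $\hat D$ by $\exp(t\nabla_i)$. Here $\nabla_i$ is the covariant derivative along $T_i\,\partial/\partial T_i$.

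\emph{Step 1: descent.} The adic curve is obtained from a closed annulus $I$, with $\infty$ in its interior, by gluing the two boundary circles $J$ and $J'$ along $\varphi$. For $*\in\{I,J,J'\}$ let $\BB_*$ be the corresponding period sheaf \cite{KL}. We use the spectral norm with $|p|=1/p$, so that $\varphi:\BB_J\to\BB_{J'}$ is an isometry. We have
\[ \BB_*(\TT_\infty)=\widehat{\bigoplus}_{\alpha\in\ZZ[1/p]^n}\BB_*(C)\,[T^\flat]^\alpha, \]
and we let $A_*$ be the part with $\alpha\in\ZZ^n$. If $\alpha_i\notin\ZZ$, then $[\varepsilon^{\alpha_i}]-1$ divides $[\varepsilon^{1/p}]-1$ in $A_{\inf}$, and the latter element has no zero on $I$. Hence:
\begin{equation}\label{eq:TS}
\parbox{0.85\textwidth}{On the part with $\alpha_i\notin\ZZ$, the operator $\gamma_i-1$ has an inverse whose norm is bounded in terms of $I$ alone.}
\end{equation}

We claim that, for large $m$, the sheaf $\LL\otimes\BB_I$ has a basis over $\TT_\infty$ on which $\Gamma$ acts by matrices over $A_I$ that are as close to $1$ as we wish. This is proved by successive approximation, as follows. Let a profinite group act isometrically on a Banach algebra $\mathfrak B$, preserving a closed, possibly non-unital, subalgebra $\mathfrak A$. Suppose there is a constant $c$ such that, for each continuous $1$-cochain $f$ in $\mathfrak B/\mathfrak A$, some $b$ satisfies $\|b\|\leq c\|f\|$ and $\|f-db\|\leq c\|df\|$. Consider a matrix cocycle $1+f$ with $\|f\|\leq\eta$, whose class $\bar f$ modulo $\mathfrak A$ has norm $\eta'$. Then $\|d\bar f\|\leq\eta\eta'$. Changing basis by a lift of $1-b$ moves the cocycle by $O(\eta')$ and replaces $\eta'$ by $O(\eta\eta')$. If $\eta$ is small in terms of $c$, the iteration converges to a cocycle with $f$ defined over $\mathfrak A$.

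Apply this first, with $\mathfrak A=0$, to the group of the cover of $\TT_\infty$ that trivializes $\LL$. The hypothesis holds with any $c>1$ by almost purity \cite{KL}. Then apply it to $\Gamma$ with $\mathfrak A=A_I$, where the hypothesis holds by \eqref{eq:TS}. This proves the claim. Let $N_*$ be the $A_*$-span of the resulting basis.

\emph{Step 2: uniqueness.} Suppose a matrix $\Xi$ over $\BB_*(\TT_\infty)$ satisfies $\gamma_i(\Xi)=R_i\Xi R_i'$ for all $i$, where $R_i$ and $R_i'$ are matrices over $A_*$ close to $1$. Then $\Xi$ has entries in $A_*$. Indeed, its component in a nonzero class of exponents modulo $\ZZ^n$ satisfies the same equations, and so it vanishes by \eqref{eq:TS}. The same argument works modulo $t$.

Taking for $\Xi$ the matrix of $\varphi$ gives $\varphi(N_J)\subset N_{J'}$. Next take the matrix over $\BB_\dR(\TT_\infty)$ that compares bases of $N_I$ and $\hat D$, or its inverse. Applying the argument to the lowest $t$-adic coefficient of each component gives
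\[ N_I\otimes_{A_I}\hat A[1/t]=\hat D[1/t]. \]

Since $\infty$ is the only zero of $t$ on $I$, the ring $\hat A$ is the $t$-adic completion of $A_I$. So $N'=N_I[1/t]\cap\hat D$ is a closed submodule of $t^{-j}N_I$ containing $t^jN_I$, for some $j$, and its $t$-adic completion is $\hat D$. On $N_*$ we have $\|\gamma_i-1\|<1$, so $\log\gamma_i$ is a bounded operator. It induces $t\nabla_i$ on $\hat D$. Hence $\partial_i=t^{-1}\log\gamma_i$ is a bounded operator on $N'$ that induces $\nabla_i$. It is also bounded on $N_J$ and $N_{J'}$, where $t$ is a unit.

\emph{Step 3: transport.} Lift $\xi_0$ to the point $\tilde\xi_0$ of $\TT_\infty$ with $T^\flat=1$. If $U$ is small, every $\xi\in U(C')$ has a lift $\tilde\xi$ for which the elements $\lambda_i=\log[T_i^\flat(\tilde\xi)]\in P_1$ are as small in $\BB_I(C')$ as we wish, uniformly in $C'$. Use $x$ and $x_0$ to trivialize $\LL$ at $\xi$ and $\xi_0$, and set
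\[ g\bigl(v(\tilde\xi)\bigr)=\sum_{\alpha\in\ZZ_{\geq0}^n}\frac{\lambda^\alpha}{\alpha!}\,(\partial^\alpha v)(\tilde\xi_0),\qquad v\in N_*[1/t]. \]
The series converges. By the Leibniz rule and Taylor's formula it is semilinear for the evaluation of $A_*$ at $\tilde\xi$. So it defines a matrix $g$ over $\BB_*(C')[1/t]$, compatibly with restriction from $I$ to $J$ and $J'$.

We have $\lambda_i\partial_i=(\lambda_i/t)\log\gamma_i$. Frobenius fixes $\lambda_i/t$, commutes with $\Gamma$, and maps $N_J$ into $N_{J'}$. Therefore $\varphi(g|_J)=g|_{J'}$. So the entries of $g$ are meromorphic functions on the curve with poles only at $\infty$; that is, they lie in $B_e$.

For $v\in N'$ the series is the Taylor series of the connection on $\hat D$. Thus $g$ maps $\Lambda_x(\gf)$ to $\Lambda_{x_0}(\gf)\otimes B_\dR^+$, and it reduces modulo $t$ to parallel transport. In particular it is an isomorphism of these lattices. It fixes the $G$-invariant tensors, because these are horizontal, and so it lies in $G(B_e)$.
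\end{proof}

\subsection{The main inequality}
In the product case, a decomposition $G=G_1\times G_2$ over $\QQ$ induces decompositions of all the objects above, which we indicate by subscripts. The quantity
\[ c(x)=\dim G-\dim S-\beta(x) \]
is additive in such decompositions.

\begin{proposition}\label{prop:step}
Assume the product case, and let $x\in S_\infty(C')$ be such that $\xi$ is Hodge generic and not defined over $C$. There is a decomposition $G=G_1\times G_2$ with $G_1\neq1$ such that
\[ \trdeg\bigl(C(\per(x))/C(\per(x_2))\bigr)\geq c(x_1)+1. \]
\end{proposition}

\begin{proof}
\emph{Step 1: moving $\xi$ into a polydisc.} Let $k'=k\{y\}$ be the last step of a chain \eqref{eq:chain} for a set of affine coordinates of $\xi$. Then $x\in S_\infty(k')$. Regard $x$ as a base point $x_0$ over $k'$, and choose $h_0$ for it as in \eqref{eq:cartan}. Let $U$ be a polydisc over $k'$ as in Proposition \ref{prop:transport}. We take it so small that the frame of $h_0$ extends to a horizontal section $\Phi$ over $U$, with values in an affine open of $\Pc$.

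Choose a complete algebraically closed $C''\supsetneq k'$. Lemma \ref{lem:move}, with a small $\eta\notin k'$, gives a $k$-embedding $\sigma:k'\to C''$ such that $\sigma\xi$ lies in $U(C'')$ and is not defined over $k'$. Applying $\sigma$ preserves Hodge genericity and $\beta$, and it commutes with $\per$. Enlarging the base field can only lower the transcendence degree in the statement. So we may replace $(C,C',x)$ by $(k',C'',\sigma x)$.

We are now in the situation where $x_0$, $h_0$, $U$ and $\Phi$ are defined over $C$, and $\xi\in U(C')\setminus U(C)$. Let $g\in G(B_e)$ be given by Proposition \ref{prop:transport}. In \eqref{eq:cartan} we may take
\[ h=g^{-1}h_0,\qquad\text{and then}\qquad\phi=\Phi(\xi). \]

\emph{Step 2: differentiating $h$.} Lift the coordinates of $\xi$ in $U$ to elements $b_i\in P_1$. Apply Proposition \ref{prop:der} to the tuple $u$ formed by the entries of $g$ and the $b_i/t$. We obtain $L$, $\Dc$, $L_0$ and $\kappa$. Let $\kappa_0$ be the residue field of $L_0$, and let $C_0$ be the field of constants of $\Dc$ in $\kappa$. Then $C\subset\kappa_0\subset C_0$. By property (2), $\phi$ is a $\kappa$-point of $\Pc$, and $\bar\delta\phi=d\Phi(\bar\delta\xi)$ is horizontal for all $\delta\in\Dc$.

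Let $O$ and $O_0$ be the completions of the valuation rings of $L$ and $L_0$, so that
\[ B_\dR^+(C)\subset O_0\subset O\subset B_\dR^+. \]
Since $h\in G(O[1/t])$, the Cartan decomposition lets us choose $k,k'\in G(O)$ in \eqref{eq:cartan}. In particular $\bar h\in\Yc(\kappa)$.

Let $\delta:O\to B_\dR^+$ be any $B_\dR^+(C)$-linear derivation, with reduction $\bar\delta:\kappa\to C'$. Put $v=k^{-1}\delta k$ and $v'=\delta k'\cdot k'^{-1}$. In terms of the weights of $\mu$,
\begin{equation}\label{eq:MC}
-g^{-1}\delta g=\delta h\cdot h^{-1}=\Ad(k)\bigl(t^{-1}(v'_{-1}+tv_{-1})+(v_0+v_0')+(v_1+tv_1')\bigr).
\end{equation}
This lies in the lattice
\[ \Ad(k)\bigl((t^{-1}\gf_{-1}\oplus\gf_0\oplus\gf_1)\otimes B_\dR^+\bigr)=\gf\otimes B_\dR^++\Lambda_x(\gf). \]
Let $E$ be the modification of $\gf\otimes\Oc$ along this lattice. (This is the bundle that gives the Banach-Colmez tangent spaces of \cite{IW, HK3}.)

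The residues of $v_{-1}'$, $v_0+v_0'$ and $v_1$ are coordinates on the tangent space $T_{\bar h}\Yc$. So we can identify the fiber of $E$ at $\infty$ with $T_{\bar h}\Yc$ in such a way that \eqref{eq:MC} has value $\bar\delta\bar h$. The coordinate $v_1$ is the derivative of $\tau$, and $v_{-1}'$ is the derivative of the Hodge filtration $z$. Hence
\begin{equation}\label{eq:kernels}
\ker\bigl(E\to T_\tau\Fl\bigr)=\gf_x,\qquad\ker\bigl(E\to T_z(Q'\backslash G)\bigr)=\gf\otimes\Oc.
\end{equation}

Each $\delta\in\Dc$ extends continuously to $O$, and $g^{-1}\delta g$ is then a global section of $E$. Let $F\subset E$ be the subsheaf generated by these sections. By property (1), $F$ is positive.

We check that $F\neq 0$. Otherwise $\Dc$ kills $g$, and hence $z$. Since $z$ is the image of $\xi$ under the period map of $\Phi$, which is \'etale, $\Dc$ also kills $\xi$. Then $\delta(b_i/t)\in B_e\cap B_\dR^+=\QQ_p$. So $\Dc u$ generates a trivial bundle, contrary to (1). Thus $\deg F\geq1$.

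Let $G_2$ be the product of the simple factors on which $\xi$ is defined over $C_0$, and let $G_1$ be the product of the others. Then $\Dc$ kills $\phi_2$, by horizontality, and so it kills $z_2$. By \eqref{eq:kernels} the projection of $F$ to $E_2$ lands in a trivial bundle. It is therefore zero. So $F\subset E_1$, and $G_1\neq1$. Moreover $\Dc$ kills $\bar h_2$, and therefore
\begin{equation}\label{eq:const}
C(\per(x_2))\subset C_0.
\end{equation}

\emph{Step 3: the upper bound.} Let $r$ be the rank of the family $(\bar\delta\bar h)_{\delta\in\Dc}$, that is, the dimension of the image of $F$ in $T_{\bar h}\Yc$. We claim that
\begin{equation}\label{eq:upper}
\trdeg\bigl(\kappa_0(\bar h)/\kappa_0(\tau)\bigr)\leq r+\beta(x_1)-1.
\end{equation}
Let $R\subset T_{\bar h}\Yc$ be the space of vectors $\bar\delta\bar h$, where $\bar\delta$ now runs over \emph{all} $\kappa_0$-linear derivations $\kappa\to C'$. Let $R'$ be its image in $T_\tau\Fl$. The left side of \eqref{eq:upper} is $\dim R-\dim R'$.

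Choose compatible coefficient fields, so that $O_0\subset O\subset B_\dR^+$ becomes $\kappa_0[[t]]\subset\kappa[[t]]\subset C'[[t]]$. Acting on coefficients lifts any such $\bar\delta$ to an $O_0$-linear derivation $\delta:O\to B_\dR^+$. By property (3), $g^{-1}\delta g$ lies in $F\otimes B_\dR$. By \eqref{eq:MC} it lies in the completed stalk of $E$. So the image in $T_{\bar h}\Yc$ of the saturation of $F$ in $E$ contains $R$.

Let $F'$ be the preimage of $R$ in this saturation. Then $F\subset F'\subset E_1$, and $F'$ surjects onto $R$. Hence
\[ \deg F'\geq\deg F+\dim R-r\geq1+\dim R-r. \]
On the other hand, by \eqref{eq:kernels} the kernel of $F'\to R'$ is a subsheaf of $(\gf_x)_1$, and so
\[ \deg F'\leq\beta(x_1)+\dim R'. \]
Together these inequalities give \eqref{eq:upper}.

\emph{Step 4: the lower bound.} Lemma \ref{lem:diffAS}, applied to $S_1$, gives
\[ \trdeg_{C_0}C_0(\phi_1,\bar h_1)\geq\dim G_1+r. \]
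Consider the tower
\[ C_0(\per(x_1))\subset C_0(\per(x_1),\bar h_1)\subset C_0(\phi_1,\bar h_1). \]
The bottom field contains $\kappa_0(\tau)$, so by \eqref{eq:upper} the first step has transcendence degree at most $r+\beta(x_1)-1$. By \S\ref{ss:lattice} the second has transcendence degree at most $\dim S_1$. Hence $\trdeg_{C_0}C_0(\per(x_1))\geq c(x_1)+1$, and we conclude by \eqref{eq:const}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first reduce to $G=H$. After a Hecke translation, $\xi$ comes from a Hodge generic point of the Shimura variety of a subdatum with group $G'\subset G$. The constructions of \S\ref{ss:lattice} apply to $G'$ and are functorial. The variety $\Hc$ of $G'$ maps to that of $G$ with finite fibers, and it also maps to that of $H$. The same holds for $S\times\Fl$. So passing from $G$ to $H$ does not raise either transcendence degree. It does not change $d(\xi)$, since the discarded components of $\xi$ are defined over $C$. It does not raise $\beta(x)$, since $\Lie H$ is a direct summand of the $G'$-module $\gf$. After a change of level, we may thus assume that we are in the product case, that $\xi$ is Hodge generic, and that no component of $\xi$ is defined over $C$.

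In this situation, Proposition \ref{prop:step} and induction on the number of simple factors give
\begin{equation}\label{eq:plusone}
\trdeg_CC(\per(x))\geq c(x)+1\qquad\text{if }G\neq1.
\end{equation}

Choose a chain \eqref{eq:chain} for a set of affine coordinates of $\xi$. Its length $m$ is at least $d(\xi)$. Let $x^{(j)}$ be the projection of $x$ to the product of the factors on which $\xi$ is defined over $k_j$ but not over $k_{j-1}$. The field $C(y_j,\per(x^{(j)}))$ is contained in both $k_j$ and $C(\per(x))$, and
\[ \trdeg_{k_{j-1}}k_{j-1}\bigl(y_j,\per(x^{(j)})\bigr)\geq c(x^{(j)})+1. \]
If there are such factors, this follows from \eqref{eq:plusone} over the base field $k_{j-1}$. If there are none, it holds because $y_j\notin k_{j-1}$. Summing over $j$ gives
\[ \trdeg_CC(\per(x))\geq c(x)+m\geq c(x)+d(\xi), \]
which is \eqref{eq:main2}. The fibers of $\Hc\to S\times\Fl$ have dimension $\dim M=\dim G-2\dim S$, so \eqref{eq:main1} follows.
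\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geom}]
In (1), inequality \eqref{eq:main1} gives $\dim Z\leq\dim W-d(\xi)<\dim S$. In (2), it gives
\[ \trdeg_CC(\xi)+\dim W\geq\trdeg_CC(\xi,\tau)\geq\dim Z+\dim W, \]
so $\xi$ is Zariski dense in $Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ell}]
Take $G=\mathrm{PGL}_2^n$. The hypotheses say that $\xi$ is Hodge generic and has no component defined over $C$. So $\dim H=3n$ and $\dim Z=n$. By the Weil pairing, the two graded pieces of the Hodge-Tate comparison for $E_i$ are dual to each other. Hence $\per(x)$ is algebraic over the field generated over $C$ by the $j_i$, $\omega_{i,1}$ and $\omega_{i,2}$. A supersingular factor contributes $0$ to $\beta(x)$, and any other factor contributes $1$. So $\beta(x)=n-m$, and Theorem \ref{thm:main} gives both bounds.
\end{proof}

\section{Generalizations}\label{sec:Generalizations}

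Theorem \ref{thm:main} says nothing when $\xi$ is defined over $C$, so it does not contain the transcendence theorems of \cite{Howe, HK1}. It does suggest a statement about numbers, related to it as Schanuel's conjecture is related to the theorem of Ax.

\begin{conjecture}
Let $x\in S_\infty(\CC_p)$ be basic, and let $Z$ be the smallest weakly special subvariety of $S_{\overline\QQ_p}$ containing $\xi$. Then $\trdeg_{\overline\QQ_p}\overline\QQ_p(\xi,\tau)\geq\dim Z$.
\end{conjecture}

\begin{remark}
Our proof does not give this. Lemma \ref{lem:key} produces positive slopes because the conjugates of an element of $C'\setminus C$ over $C$ do not form a locally compact set. The conjugates of an element of $\CC_p$ over $\QQ_p$ form a compact set. One might hope to recover positivity from derivations that also move the point $\infty$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BT} \textsc{B. Bakker and J. Tsimerman}, \textit{Functional transcendence of periods and the geometric Andr\'e-Grothendieck period conjecture}. arXiv:2208.05182.

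\bibitem{BCFN} \textsc{D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo}, \textit{A differential approach to Ax-Schanuel, I}. arXiv:2102.03384.

\bibitem{BM} \textsc{F. Bogomolov and M. McQuillan}, \textit{Rational curves on foliated varieties}. Foliation theory in algebraic geometry. Springer (2016), 21--51.

\bibitem{Bost} \textsc{J.-B. Bost}, \textit{Algebraic leaves of algebraic foliations over number fields}. Publ. Math. IH\'ES {\bf93} (2001), 161--221.

\bibitem{CS} \textsc{A. Caraiani and P. Scholze}, \textit{On the generic part of the cohomology of compact unitary Shimura varieties}. Ann. of Math. {\bf186} (2017), 649--766.

\bibitem{CLL} \textsc{A. Chambert-Loir and F. Loeser}, \textit{A nonarchimedean Ax-Lindemann theorem}. Algebra Number Theory {\bf11} (2017), 1967--1999.

\bibitem{DLLZ} \textsc{H. Diao, K.-W. Lan, R. Liu and X. Zhu}, \textit{Logarithmic Riemann-Hilbert correspondences for rigid varieties}. J. Amer. Math. Soc. {\bf36} (2023), 483--562.

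\bibitem{DY} \textsc{H. Diao and Z. Yao}, \textit{Monodromy and rigidity of crystalline local systems}. arXiv:2509.19813.

\bibitem{Faltings} \textsc{G. Faltings}, \textit{A $p$-adic Simpson correspondence}. Adv. Math. {\bf198} (2005), 847--862.

\bibitem{FF} \textsc{L. Fargues and J.-M. Fontaine}, \textit{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}. Ast\'erisque {\bf406} (2018).

\bibitem{Hartshorne} \textsc{R. Hartshorne}, \textit{Cohomological dimension of algebraic varieties}. Ann. of Math. {\bf88} (1968), 403--450.

\bibitem{Howe} \textsc{S. Howe}, \textit{Transcendence of the Hodge-Tate filtration}. J. Th\'eor. Nombres Bordeaux {\bf30} (2018), 671--680.

\bibitem{HK1} \textsc{S. Howe and C. Klevdal}, \textit{Admissible pairs and $p$-adic Hodge structures I: Transcendence of the de Rham lattice}. arXiv:2308.11065.

\bibitem{HK2} \textsc{S. Howe and C. Klevdal}, \textit{Admissible pairs and $p$-adic Hodge structures II: The bi-analytic Ax-Lindemann theorem}. arXiv:2308.11064.

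\bibitem{HK3} \textsc{S. Howe and C. Klevdal}, \textit{Admissible pairs and $p$-adic Hodge structures III: Variation and unlikely intersection}. arXiv:2603.22610.

\bibitem{HL} \textsc{S. Howe and R. Li}, \textit{$\QQ_p$-analytic intersections of $\CC_p$-analytic manifolds with perfectoid Banach-Colmez spaces}. arXiv:2611.31104.

\bibitem{IW} \textsc{A. B. Ivanov and J. Weinstein}, \textit{The smooth locus in infinite-level Rapoport-Zink spaces}. Compos. Math. {\bf156} (2020), 1846--1872.

\bibitem{KL} \textsc{K. S. Kedlaya and R. Liu}, \textit{Relative $p$-adic Hodge theory: foundations}. Ast\'erisque {\bf371} (2015).

\bibitem{Kirby} \textsc{J. Kirby}, \textit{Exponential algebraicity in exponential fields}. Bull. Lond. Math. Soc. {\bf42} (2010), 879--890.

\bibitem{LZ} \textsc{R. Liu and X. Zhu}, \textit{Rigidity and a Riemann-Hilbert correspondence for $p$-adic local systems}. Invent. Math. {\bf207} (2017), 291--343.

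\bibitem{MPT} \textsc{N. Mok, J. Pila and J. Tsimerman}, \textit{Ax-Schanuel for Shimura varieties}. Ann. of Math. {\bf189} (2019), 945--978.

\bibitem{PT} \textsc{J. Pila and J. Tsimerman}, \textit{Ax-Schanuel for the $j$-function}. Duke Math. J. {\bf165} (2016), 2587--2605.

\bibitem{ScholzeHodge} \textsc{P. Scholze}, \textit{$p$-adic Hodge theory for rigid-analytic varieties}. Forum Math. Pi {\bf1} (2013), e1.

\bibitem{ScholzeTorsion} \textsc{P. Scholze}, \textit{On torsion in the cohomology of locally symmetric varieties}. Ann. of Math. {\bf182} (2015), 945--1066.

\bibitem{Shimizu} \textsc{K. Shimizu}, \textit{A $p$-adic monodromy theorem for de Rham local systems}. arXiv:2003.10951.

\end{thebibliography}
\end{document}
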